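\documentclass[11pt, letterpaper]{article}
\usepackage{paralist, fullpage, amsmath, amssymb, amsthm}
\usepackage[ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\FPHP}{\mathrm{FPHP}}
\newcommand{\cA}{\mathcal{A}}

\title{The Exact Exponent of the Weak Pigeonhole Principle\\ in Regular Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how hard it is to prove that $m$ pigeons do not fit into $n$ holes when $m$ may be far larger than $n$. For unrestricted $m$, the shortest resolution refutation has been known to have size between $2^{\Omega(n^{1/3})}$ (Razborov) and $2^{O(\sqrt{n\log n})}$ (Buss and Pitassi), and we know of no better bounds for regular resolution. We close this gap for regular resolution by improving both sides: for every $m>n$, the optimal size is
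\[
2^{\Theta(\sqrt n+n/\log(2m/n))}.
\]
The upper bound is also new for general resolution. The lower bound extends to irregular proofs: if no variable is resolved more than $\rho$ times on a path, the size is $2^{\Omega(\sqrt{n/\log(\rho n)})}$. Hence the exponent $1/2$ can only be beaten by proofs that re-resolve a variable exponentially often. We do not rule out such proofs. Our lower bound, like Juba's analysis of proof search, divides the literals of a wide clause into balanced and implied ones, here for a random partial matching that occupies a constant fraction of the holes.
\end{abstract}

\newpage

\section{Introduction}

The pigeonhole principle gave the first superpolynomial lower bound for general resolution: Haken~\cite{haken85} showed that refuting the claim that $n+1$ pigeons fit into $n$ holes takes size $2^{\Omega(n)}$. With $m$ pigeons the principle becomes weaker and potentially easier to prove. Buss and Tur\'an~\cite{bt88} extended Haken's bound to $2^{\Omega(n^2/m)}$, which says nothing once $m\geq n^2$. Buss and Pitassi~\cite{bp97} then found that extra pigeons really do help. Their refutations have size $2^{O(\log m+n\log n/\log m)}$, which is $2^{O(\sqrt{n\log n})}$ for the best choice of $m$.

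Lower bounds for large $m$ were first obtained for restricted proofs. Razborov, Wigderson and Yao~\cite{rwy02} studied regular resolution in the equivalent form of read-once branching programs. They proved exponential bounds for programs that finish with one pigeon, or with one hole, before moving to the next. In the latter case their bound is $2^{\Omega(\sqrt n+n/\log m)}$. Pitassi and Raz~\cite{pr04} proved a $2^{n^{\Omega(1)}}$ bound for all regular proofs, and Raz~\cite{raz04} removed the regularity assumption. Razborov~\cite{razborov01,razborov03} improved the bounds to $2^{\Omega(n^{1/3})}$ and $2^{\Omega(n/\log^2m)}$. The question of where the truth lies between the exponents $1/3$ and $1/2$ appears in his survey~\cite{razborov02}. Later work treated other variants of the principle~\cite{razborov04,rnrs20}, but to our knowledge neither bound has been improved, even for regular resolution.

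In this work we answer the question for regular resolution, up to a constant factor in the exponent and for every $m$. The idea behind our lower bound has a parallel in a different subject. Juba~\cite{juba13} analyzed proof search from randomly masked examples by sorting the literals of a wide clause into two kinds. A literal is \emph{balanced} if it retains a fair chance of being true given what has been seen, and \emph{implied} if what has been seen essentially fixes it. A random partial assignment satisfies a clause with many balanced literals with high probability, however dependent the literals are. Only the implied literals need a separate argument, and Juba removes them using short clauses learned from the examples.

We make a similar division for a random partial matching of pigeons to holes. Here a literal is implied to be false when its hole is already taken. Razborov's argument in~\cite{razborov03} allows for the worst possible placement of the taken holes, and so takes only $O(n/\log m)$ of them. We take $\Omega(n)$ holes and show that a constant fraction of the relevant literals nevertheless remain balanced. This gains a factor of $\log m$ in the exponent.

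\subsection{The results in more detail}

We write $\PHP^m_n$ for the usual CNF encoding, and $\FPHP^m_n$ for the \emph{functional} version, which also forbids a pigeon from using two holes. The size of a refutation counts only the clauses that it uses. Logarithms are base two unless written $\ln$.

\begin{theorem}[Main theorem, cf.\ Theorems~\ref{regular-lb} and~\ref{upper}]\label{main}
For all $m>n\geq2$, the smallest regular resolution refutations of $\PHP^m_n$ and of $\FPHP^m_n$ have size
\[
2^{\Theta\left(\sqrt n+\frac{n}{\log(2m/n)}\right)}.
\]
The upper bound is achieved by a refutation that resolves its variables in a fixed order.
\end{theorem}

So the optimal size is $2^{\Theta(\sqrt n)}$ when pigeons are unlimited. For $m=n^2$ it is $2^{\Theta(n/\log n)}$, where the bounds cited above give $2^{\Omega(n/\log^2n)}$ and $2^{O(n)}$. Our refutations proceed one hole at a time, so they also show that the corresponding lower bound of~\cite{rwy02} is tight for $m\geq n^2$.

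The lower bound tolerates a great deal of irregularity. Call a refutation \emph{read-$\rho$} if no variable is resolved more than $\rho$ times on any path.

\begin{theorem}[cf.\ Theorem~\ref{rho-lb}]\label{main-rho}
Every read-$\rho$ resolution refutation of $\PHP^m_n$ has size $2^{\Omega(\sqrt{n/\log(\rho n)})}$.
\end{theorem}

In particular, the optimal size with unlimited pigeons is $2^{n^{1/2-o(1)}}$ for every $\rho\leq2^{n^{o(1)}}$. A refutation of size $2^{n^{1/2-\delta}}$ would have to resolve a single variable $2^{\Omega(n^{2\delta})}$ times on one path. Since a refutation of size $S$ is read-$S$, Theorem~\ref{main-rho} also recovers Razborov's $2^{\Omega(n^{1/3})}$ bound. It does not improve that bound for completely unrestricted proofs. For those, our contribution is the upper bound $2^{O(\sqrt n)}$, and the gap between $1/3$ and $1/2$ remains open.

The lower bound is proved by an adversary who walks from the empty clause toward the axioms. Each pigeon has a random threshold. When the current clause excludes that many holes for the pigeon, the adversary privately gives it a random free hole. He can continue until $\Omega(n)$ pigeons hold holes at once. At that point, a constant fraction of them have passed their thresholds by a further \emph{window} of about $n/\log m$ holes, and each one's private hole has missed its window. If the windows were mostly free when the holes were drawn, this has probability $2^{-\Omega(n/\log m)}$ for any one clause. To show that they were mostly free, we observe that a window is determined by a pigeon and two clauses of the proof, so a short proof has few windows.

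The upper bound follows Buss and Pitassi in discarding groups of pigeons as the holes are examined. They shrink the population by a factor of about $B$ for every $B$ holes. We shrink it by only a constant factor, and keep the surviving population describable with $O(B)$ bits beyond its position.

\section{The setting: background and approach}

\paragraph{The formulas.}
The variables are $x_{ij}$ for pigeons $i\in[m]$ and holes $j\in[n]$.

\begin{definition}[Pigeonhole formulas]
$\PHP^m_n$ consists of the \emph{pigeon clauses} $P_i=\bigvee_jx_{ij}$ and the \emph{hole clauses} $\neg x_{ij}\vee\neg x_{i'j}$ for $i\neq i'$. $\FPHP^m_n$ also contains the \emph{functional clauses} $\neg x_{ij}\vee\neg x_{ij'}$ for $j\neq j'$.
\end{definition}

Any refutation of $\PHP^m_n$ also refutes $\FPHP^m_n$. For Theorem~\ref{main} we therefore prove the upper bound for the former and the lower bound for the latter.

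\paragraph{Resolution and programs.}
A resolution refutation derives the empty clause by steps that infer $C\vee D$ from $C\vee x$ and $D\vee\neg x$. It is \emph{regular} if it is read-$1$. We use the standard top-down view of such proofs.

\begin{definition}[Program]
A \emph{program} for a CNF $\varphi$ is a rooted directed acyclic graph in which each node $v$ carries a partial assignment $\alpha_v$, such that
\begin{compactitem}
\item the root carries the empty assignment;
\item each inner node $v$ \emph{queries} a variable $x$ unassigned by $\alpha_v$, and has children $v_0,v_1$ with $\alpha_{v_b}\subseteq\alpha_v\cup\{x\mapsto b\}$;
\item each leaf $v$ is labeled by a clause of $\varphi$ that $\alpha_v$ falsifies.
\end{compactitem}
Its size is its number of nodes. It is \emph{read-$\rho$} if no path queries a variable more than $\rho$ times.
\end{definition}

A refutation is a program: let $\alpha_v$ be the minimal assignment falsifying the clause at $v$. Conversely, given a program, we can work up from the leaves and give each node a clause falsified by $\alpha_v$. We copy a child's clause if it omits the queried variable, and otherwise resolve the two children's clauses. The variables resolved on a path then form a subsequence of the queries on a path of the program. So the two models agree on size and on $\rho$, and an order on the queries is preserved.

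\paragraph{Live, active and deep pigeons.}
Fix a program of size $S$ for $\PHP^m_n$ or $\FPHP^m_n$. Let
\[
J_i(v)=\{j:\alpha_v(x_{ij})=0\}
\]
be the set of holes \emph{excluded} for pigeon $i$ at node $v$. Call $i$ \emph{live} at $v$ if a leaf labeled $P_i$ is reachable from $v$. Along a path, a pigeon that stops being live never becomes live again. Let $M$ be the set of pigeons live at the root, and $m_0=|M|$. Then
\begin{equation}\label{m0}
n<m_0\leq\min\{m,S\}.
\end{equation}
The first inequality holds because otherwise a matching of $M$ into the holes would satisfy the clauses at all of the leaves.

\begin{definition}[Active and deep pigeons]
Given a positive integer $w$ and integer thresholds $0\leq\tau_i\leq n/2$ for $i\in M$, the \emph{active} and \emph{deep} pigeons at $v$ are, respectively,
\[
A(v)=\{i\text{ live at }v:|J_i(v)|\geq\tau_i\},\qquad
D(v)=\{i\text{ live at }v:|J_i(v)|\geq\tau_i+w\}.
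\]
On a path from the root, $i$ is \emph{activated} at $v$ if $i\in A(v)$ and either $v$ is the root or $i$ was not active at the preceding node.
\end{definition}

The next proposition is our only use of regularity. That a read-once program cannot forget anything about a live pigeon is familiar from~\cite{rwy02,pr04}.

\begin{proposition}\label{activations}
If $i$ is activated at $v$, then $|J_i(v)|=\tau_i$. On any path, each pigeon is activated at most $\rho n$ times if the program is read-$\rho$, and at most once if it is read-$1$.
\end{proposition}
\begin{proof}
If $\tau_i=0$, the only activation is at the root, where $J_i$ is empty. Otherwise, note that a step adds at most one hole to $J_i$, and does so only by querying a variable of pigeon $i$. An activation is thus such a step, taking $|J_i|$ from $\tau_i-1$ to $\tau_i$. There are at most $\rho n$ of these.

Now let the program be read-$1$. Suppose that $j\in J_i(v)\setminus J_i(v')$ for a child $v'$ of $v$ at which $i$ is live. Then $x_{ij}$ was queried before $v$ and is unassigned at $v'$. It must be queried again on the way from $v'$ to a leaf labeled $P_i$, which is impossible. So $J_i$ only grows while $i$ is live, and $i$ is activated at most once.
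\end{proof}

\paragraph{Balanced draws.}
We will make random choices whose distributions depend on the entire past. Part (a) below resembles the argument that Juba~\cite{juba13} uses for clauses with many balanced literals, but is stated for such a process. It descends from the random restriction method~\cite{haken85,bp96}. Part (b) is a standard tail bound, which we use to limit the number of implied literals.

\begin{lemma}\label{draws}
Consider a random process that makes a bounded number of draws in sequence. Before each draw, the past determines whether it is \emph{marked} and, if so, a target set. A marked draw \emph{hits} if it lands in its target.
\begin{compactenum}[(a)]
\item If each marked draw hits with conditional probability at least $p$, then the probability that there are at least $\ell$ marked draws and no hits is at most $e^{-p\ell}$.
\item If there are at most $\ell$ marked draws, and each hits with conditional probability at most $p$, then the probability of at least $y$ hits is at most $e^{p\ell}2^{-y}$.
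\end{compactenum}
\end{lemma}
\begin{proof}
For (a), given that the first $s$ marked draws occurred and missed, the next one occurs and misses with probability at most $1-p$. For (b), if $X$ hits have occurred among $L$ marked draws so far, then $2^X(1+p)^{-L}$ is a supermartingale. So at the end $\mathbb{E}[2^X]\leq(1+p)^\ell\leq e^{p\ell}$, and Markov's inequality applies.
\end{proof}

\section{Lower bounds}

We prove one bound with adjustable parameters and then specialize it twice. Fix a program as above. Let $N$ be an upper bound on the number of activations of a pigeon on a path, valid for all thresholds. Let $r,w,k,u$ be positive integers satisfying
\begin{equation}\label{params}
rw\leq\frac n2,\qquad 2^r\geq\frac{8m_0}{k},\qquad ku\leq\frac n{1000},\qquad
k\ln N\leq\frac w{200},\qquad \ln N\leq\frac{uw}{16n}.
\end{equation}
The adversary will use $r+1$ threshold values spaced $w$ apart. He will serve fewer than $k$ active pigeons at a time, and draw $u$ holes for each. Put
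\[
\lambda=\min\{k,\ kuw/n\},\qquad\theta=S^3e^{-\lambda/128}.
\]
Note that $w\geq1000\lambda$ by~\eqref{params}. Our goal is to show that $\theta\geq1/8$.

\begin{definition}[Windows]
For each $i\in M$ and each pair of nodes $v',v$ with $|J_i(v)\setminus J_i(v')|\geq w$, fix a set $W(i,v',v)\subseteq J_i(v)\setminus J_i(v')$ of exactly $w$ holes. These sets are the \emph{windows} of the program.
\end{definition}

There are at most $S^3$ windows, and they are fixed before any random choice is made.

\subsection{Choices made before the walk}

We first choose the thresholds, together with a set $G_i$ of holes that pigeon $i$ is permitted to use. The geometric distribution of the thresholds, and property (i) below, are a form of Razborov's pigeon filter~\cite{razborov01,razborov03}.

\begin{lemma}\label{static}
If $\theta<1/8$, there are thresholds $\tau_i\in\{0,w,\ldots,rw\}$ and sets $G_i\subseteq[n]$, for $i\in M$, such that
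\begin{compactenum}[(i)]
\item fewer than $k$ pigeons are active at the root, and every node with $|A(v)|\geq k$ has $|D(v)|\geq k/8$;
\item if every variable $x_{ij}$ that $\alpha_v$ sets to $1$ has $i\in M$ and $j\in G_i$, then there are fewer than $w/20$ such variables;
\item $|G_i\setminus J_i(v)|\geq n/8$ whenever $|J_i(v)|\leq n/2$;
\item every window $W(i,v',v)$ contains at least $w/4$ holes of $G_i$.
\end{compactenum}
\end{lemma}
\begin{proof}
Independently for each $i\in M$, choose $t_i\in\{0,\ldots,r\}$ with $\Pr[t_i\leq t]=2^{t-r}$, and put $\tau_i=t_iw$. Put each hole in $G_i$ independently with probability $1/2$. We repeatedly use the following case of Hoeffding's inequality: among $s$ fair coins, fewer than $s/4$ are heads with probability at most $e^{-s/8}$.

The expected number of pigeons with $t_i=0$ is $m_02^{-r}\leq k/8$. So with probability at least $3/4$ there are fewer than $k/2$ of them. These are exactly the pigeons active at the root.

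Fix a node $v$ and put $d_i=\min\{r,\lfloor|J_i(v)|/w\rfloor\}$. A pigeon live at $v$ is active exactly when $t_i\leq d_i$, and it is deep if $t_i\leq d_i-1$. Let $A'$ be the set of active pigeons with $d_i\geq1$. Conditioned on $A'$, the events $t_i\leq d_i-1$ for $i\in A'$ are independent and have probability $1/2$. Hence the probability that $|A'|\geq k/2$ and $|D(v)|<k/8$ is at most $e^{-k/16}$. An active pigeon outside $A'$ has $t_i=0$. So if fewer than $k/2$ pigeons have $t_i=0$, then $|A(v)|\geq k$ implies $|A'|\geq k/2$. Altogether, (i) fails with probability at most $1/4+Se^{-k/16}$.

By union bounds, properties (ii), (iii) and (iv) fail with probabilities at most $S2^{-w/20}$, $S^2e^{-n/16}$ and $S^3e^{-w/8}$, respectively. Each of these three terms, as well as $Se^{-k/16}$, is at most $\theta$. The total failure probability is at most $1/4+4\theta<1$.
\end{proof}

\subsection{The adversary's walk}

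Assume that $\theta<1/8$, and fix thresholds and sets as in Lemma~\ref{static}. The adversary keeps a \emph{pool} $R_i$ of holes for each active pigeon. At a node $v$, we say that pigeon $i$ \emph{claims} hole $j$ if $j$ is in its current pool or $\alpha_v(x_{ij})=1$. The walk is given as Algorithm~\ref{walk}. A pigeon receives a new pool exactly when it is activated at a node where the walk continues, so it receives at most $N$ pools in all.

\begin{algorithm}[t]
\DontPrintSemicolon
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\Input{A program, thresholds $\tau_i$, sets $G_i$, and integers $k,u$.}
\Output{A node of the program.}
Let $v$ be the root. No pigeon has a pool.\;
\While{$|A(v)|<k$ and $v$ is not a leaf}{
  \ForEach{$i\in A(v)$ without a pool, in increasing order}{
    Let $F$ be the set of holes in $G_i\setminus J_i(v)$ that no pigeon claims.\;
    Make $u$ independent uniform draws from $F$, and let $R_i$ be the set of holes drawn.\;
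  }
  Let $x_{ij}$ be the query at $v$. Put $b=1$ if $i\in A(v)$ and $j\in R_i$, and $b=0$ otherwise.\;
  Move to $v\leftarrow v_b$, and discard the pools of pigeons outside $A(v)$.\;
}
\Return{$v$}
\caption{Walk}\label{walk}
\end{algorithm}

\paragraph{Analysis of Algorithm~\ref{walk}.}
We first check that the walk is well defined and that it cannot end at an axiom.

\begin{lemma}\label{survive}
Suppose that the program is for $\PHP^m_n$, or that it is for $\FPHP^m_n$ and $N=u=1$. Then every set $F$ used by the walk has at least $n/16$ holes, and every node visited has fewer than $w/20$ ones. The walk ends at a node $v$ with $|A(v)|\geq k$, and there each $i\in D(v)$ has a pool disjoint from $J_i(v)$.
\end{lemma}
\begin{proof}
The walk answers $1$ to $x_{ij}$ only if $j\in R_i\subseteq G_i$. By Lemma~\ref{static}(ii), every node visited therefore has fewer than $w/20$ ones. When a pool is drawn, at most $ku+w/20\leq n/16$ holes are claimed. Also $|J_i(v)|=\tau_i\leq n/2$ by Proposition~\ref{activations}. Lemma~\ref{static}(iii) then gives $|F|\geq n/16$.

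Two invariants hold throughout. First, a current pool $R_i$ is disjoint from $J_i(v)$. This is true when the pool is drawn, and its holes are never answered $0$ for pigeon $i$ while it is held. Second, no hole is claimed by two pigeons. New pools avoid claimed holes, and an answer of $1$ concerns a hole that the same pigeon already claims.

The second invariant shows that no hole clause is falsified. At a leaf labeled $P_i$, pigeon $i$ would be live with $|J_i|=n$. It would then have been active at the preceding node and would still hold a nonempty pool, contrary to the first invariant. If $N=u=1$, each pigeon is given at most one hole during the whole walk, so no functional clause is falsified either.

The walk therefore ends at a node $v$ with $|A(v)|\geq k$, which is not the root by Lemma~\ref{static}(i). Since $w\geq1$, a pigeon that is deep at $v$ was active at the preceding node. It thus has a pool, which is disjoint from $J_i(v)$.
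\end{proof}

We next show that few of the literals in a window are implied to be false. Call the activation of $i$ at $v'$ \emph{crowded} if a pool is drawn for it and, just before the draws, more than $w/8$ holes of some window $W(i,v',v)$ are claimed.

\begin{lemma}\label{crowding}
The probability that some activation is crowded is at most $\theta$.
\end{lemma}
\begin{proof}
Fix a window $W=W(i,v',v)$ with $|A(v')|<k$; no pools are drawn at other nodes. Suppose that $W$ witnesses a crowded activation. The ones of $\alpha_{v'}$ account for fewer than $w/20$ claimed holes. So the current pools, which all belong to pigeons of $A(v')$, contain more than $w/8-w/20=3w/40$ holes of $W$.

The set $A(v')$ does not depend on the walk. Fix an index $a_{i'}\in[N]$ for each $i'\in A(v')$. Mark the draws that form the $a_{i'}$-th pool of pigeon $i'$, whenever they occur, and give them the target $W$. There are at most $ku$ marked draws, and each hits with conditional probability at most $16w/n$. By Lemma~\ref{draws}(b), the probability of at least $3w/40$ hits is at most
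\[
e^{16wku/n}\,2^{-3w/40}\leq e^{0.016w-0.051w}.
\]
Some choice of the indices includes all of the current pools, and there are at most $N^k\leq e^{0.005w}$ choices. Summing over these choices and over the windows gives a bound of $S^3e^{-0.03w}\leq\theta$.
\end{proof}

In the absence of crowding, the deep pigeons supply many balanced draws.

\begin{lemma}\label{balanced}
The probability that no activation is crowded is at most $\theta$.
\end{lemma}
\begin{proof}
Fix a node $v$ with $|A(v)|\geq k$, so that $|D(v)|\geq k/8$. Fix an index $a_i\in[N]$ for each $i\in D(v)$. Mark the draws that form the $a_i$-th pool of pigeon $i$, provided that this activation is not crowded, and give them the target $J_i(v)$. Whether a draw is marked is determined before it is made.

Consider a marked draw for pigeon $i$, made at a node $v'$. We have $|J_i(v')|=\tau_i\leq|J_i(v)|-w$, so the window $W(i,v',v)$ exists. It is contained in $J_i(v)$ and is disjoint from $J_i(v')$. At least $w/4$ of its holes lie in $G_i$, and at most $w/8$ are claimed. So at least $w/8$ of its holes lie in $F$, and the draw hits with conditional probability at least $w/(8n)$.

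Suppose that the walk ends at $v$ and no activation is crowded. Choose the indices to name the pools held at $v$. Then there are $u|D(v)|$ marked draws, and by Lemma~\ref{survive} none of them hits. By Lemma~\ref{draws}(a) and a union bound over the indices, this event has probability at most
\[
\left(Ne^{-uw/(8n)}\right)^{|D(v)|}\leq e^{-uw|D(v)|/(16n)}\leq e^{-kuw/(128n)},
\]
where the first inequality uses~\eqref{params}. The walk always ends at some node with $|A(v)|\geq k$. Summing over these nodes gives a bound of $Se^{-\lambda/128}\leq\theta$.
\end{proof}

\begin{proposition}\label{general}
Under~\eqref{params}, a program for $\PHP^m_n$ has size $S\geq\frac12e^{\lambda/384}$. If $N=u=1$, the same holds for $\FPHP^m_n$.
\end{proposition}
\begin{proof}
If $\theta<1/8$, then Lemmas~\ref{crowding} and~\ref{balanced} bound the probabilities of two complementary events by less than $1/8$ each, which is impossible. So $S^3e^{-\lambda/128}\geq1/8$.
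\end{proof}

It remains to choose the parameters. Since $S\geq2$, we may assume that $n$ is large, and the proposition gives $\log S=\Omega(\lambda)$.

\begin{theorem}\label{regular-lb}
Every regular resolution refutation of $\FPHP^m_n$ has size $2^{\Omega(\sqrt n+n/\log(2m/n))}$.
\end{theorem}
\begin{proof}
By Proposition~\ref{activations} we can take $N=1$. Put
\[
u=1,\qquad k=\lfloor n/1000\rfloor\geq n/2000,\qquad
r=\lceil\log(16000\,m_0/n)\rceil,\qquad w=\lfloor n/(2r)\rfloor.
\]
If $w=0$, then $\log m_0=\Omega(n)$, and we are done because $S\geq m_0$. Otherwise~\eqref{params} holds, $w\geq n/(4r)$, and $\lambda=kw/n\geq n/(8000r)$. As $m_0>n$, we have $r=O(\log(2m_0/n))$. Hence
\[
\log S=\Omega\!\left(\frac{n}{\log(2m_0/n)}\right).
\]
Now use~\eqref{m0}. Substituting $m_0\leq m$ gives $\log S=\Omega(n/\log(2m/n))$. Substituting $m_0\leq S$ gives $(\log S)^2=\Omega(n)$.
\end{proof}

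\begin{theorem}\label{rho-lb}
If $\PHP^m_n$ has a read-$\rho$ resolution refutation of size $S$, then
\[
\log S=\Omega\!\left(\sqrt{\frac n{\log(\rho n)}}+\frac n{\log m\cdot\log(\rho n)}\right).
\]
\end{theorem}
\begin{proof}
We show that $\log S=\Omega(n/(r\ln N))$ for $N=\rho n$ and $r=\lceil\log(8m_0)\rceil$. Both terms then follow from~\eqref{m0} as before. Put
\[
w=\lfloor n/(2r)\rfloor,\qquad u=\lceil16(n/w)\ln N\rceil,\qquad k=\lfloor n/(1000u)\rfloor.
\]
If $w=0$ or $k=0$, then $n/(r\ln N)=O(1)$ and there is nothing to prove. Otherwise $k\ln N\leq w/16000$, and the other conditions in~\eqref{params} are immediate. Since $uw/n\geq1$, we get
\[
\lambda=k=\Omega(w/\ln N)=\Omega(n/(r\ln N)).\qedhere
\]
\end{proof}

\paragraph{Remarks on the argument.}
In the regular case, each deep pigeon hits its window with probability only about $1/r$. The bound comes from having $\Omega(n)$ such pigeons. Their holes far outnumber the $w$ holes of a window, so they could in principle cover it entirely. Lemma~\ref{crowding} shows that a short proof cannot arrange this.

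An irregular proof can make a pigeon inactive and then activate it again, hoping for a luckier pool. We pay for these repeated attempts by enlarging the pools until a miss has probability at most $1/N^2$. This is the source of the factor $\log(\rho n)$ in Theorem~\ref{rho-lb}. It is also why that theorem is stated without the functional clauses: a pigeon may be answered $1$ on several holes.

\section{A matching upper bound}

Fix positive integers $E$ and $B$ with $EB\geq n$. We use $m'=B4^E$ pigeons, numbered from $0$. For $0\leq e\leq E$ and $0\leq a<B4^e$, the \emph{atom} $a$ of level $e$ is the interval of pigeons $[a4^{E-e},(a+1)4^{E-e})$. For $e<E$, it is the union of its four \emph{children}, the atoms $4a,\ldots,4a+3$ of level $e+1$.

The program maintains a set of atoms whose pigeons avoid all of the holes examined so far. Each hole costs at most one atom, and we replenish the supply by splitting atoms into their children. The difficulty is that the surviving atoms may become scattered, and so expensive to remember. The following measure keeps this under control.

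\begin{definition}[Compact sets]
The \emph{cost} of a set $\cA=\{a_1<\cdots<a_p\}$ of atoms of one level is
\[
\Psi(\cA)=\sum_{l=1}^{p-1}\log\bigl(2(a_{l+1}-a_l)\bigr).
\]
The set is \emph{compact} if $|\cA|=B$ and $\Psi(\cA)\leq5B/2$.
\end{definition}

\begin{lemma}\label{compact}
Each level has at most $m'2^{5B}$ compact sets. If $\cA$ is compact, then any set of at least $3B$ of the $4B$ children of its atoms contains a compact set.
\end{lemma}
\begin{proof}
A compact set is determined by its first atom and its gaps $g_1,\ldots,g_{B-1}$, which satisfy $\prod_l(2g_l)^2\leq2^{5B}$. The number of such gap sequences is at most
\[
2^{5B}\Bigl(\sum_{g\geq1}(2g)^{-2}\Bigr)^{B-1}\leq2^{5B}.
\]

For the second claim, consider all $4B$ children. There are $3B$ gaps between siblings, each of cost $1$. Each old gap $g$ becomes $4g-3$, so its cost grows by at most $2$. The total cost is thus at most $5B/2+3B+2B=15B/2$.

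Deleting an atom does not increase the cost. It either removes a gap or merges two gaps $g,g'$, and $2(g+g')\leq(2g)(2g')$. So any $3B$ of the children have cost at most $15B/2$. Cut them into three consecutive runs of $B$ atoms. One of the runs has cost at most $5B/2$.
\end{proof}

\begin{algorithm}[t]
\DontPrintSemicolon
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\Input{Query access to an assignment to the variables of $\PHP^{m'}_n$.}
\Output{A clause that it falsifies.}
Let $\cA=\{0,\ldots,B-1\}$ be the set of atoms of level $0$.\;
\For{$e=0,\ldots,E-1$}{
  Let $\cA'$ be the set of children of the atoms in $\cA$.\;
  \For{$j=eB+1,\ldots,(e+1)B$}{
    Query $x_{ij}$ for the pigeons $i$ in the atoms of $\cA'$, in increasing order.\;
    As soon as two answers are $1$, \Return{that hole clause}.\;
    If one answer was $1$, delete that pigeon's atom from $\cA'$.\;
    If $j=n$, \Return{$P_i$ for the first pigeon $i$ in an atom of $\cA'$}.\;
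  }
  Let $\cA$ be the lexicographically first compact subset of $\cA'$.\;
}
\caption{Split-and-select}\label{split}
\end{algorithm}

\begin{theorem}\label{upper}
For all $m>n$, the formula $\PHP^m_n$ has a regular resolution refutation of size $2^{O(\sqrt n+n/\log(2m/n))}$ that resolves its variables in a fixed order.
\end{theorem}
\begin{proof}
Consider Algorithm~\ref{split}. The initial set has cost $B-1$, so it is compact. Each pass of the outer loop deletes at most $B$ of the $4B$ children. So $\cA'$ is never empty, and by Lemma~\ref{compact} it has a compact subset at the end of the pass. After hole $j$ has been processed, every pigeon in an atom of $\cA'$ has been answered $0$ on holes $1,\ldots,j$. As $EB\geq n$, the algorithm returns a falsified clause. Its queries are ordered first by hole and then by pigeon.

We turn the algorithm into a program. An inner node records $j$, $\cA$, $\cA'$, the next pigeon to be queried, and the pigeon (if any) that has answered $1$ on hole $j$. Its assignment consists of the answers so far on hole $j$, together with the zeros on all earlier holes for the pigeons in the atoms of $\cA'$. There is one leaf for each clause that can be returned, carrying the minimal assignment that falsifies it. The population of pigeons only shrinks, so each child's assignment is contained in its parent's assignment extended by the answer. By Lemma~\ref{compact}, the number of nodes is
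\[
O\bigl(n\cdot m'2^{5B}\cdot2^{4B}\cdot m'^2\bigr)=2^{O(B+E+\log n)}.
\]

If $m\geq4n$, take $E=\min\{\lfloor\log_4(m/n)\rfloor,\lceil\sqrt n\,\rceil\}$ and $B=\lceil n/E\rceil$. Then $m'\leq n4^E\leq m$, and $B+E=O(\sqrt n+n/\log(2m/n))$, as required.

If $m<4n$, run just the inner loop over all $n$ holes, with $n+1$ single pigeons as the atoms. At most $n$ of them are deleted, so one survives. This program has $2^{O(n)}$ nodes, which is the required bound in this range.
\end{proof}

Theorems~\ref{regular-lb} and~\ref{upper} together prove Theorem~\ref{main}.

\section{Directions for further work}

The main remaining question is whether general resolution also requires size $2^{\Omega(\sqrt n)}$. By Theorem~\ref{rho-lb}, a refutation with a smaller exponent would have to resolve some variable exponentially many times on one path. Our analysis cannot exclude this, because it takes a union bound over the activations of each pigeon. Razborov's linear-algebraic argument~\cite{razborov03} is unaffected by repeated activations, but it allows only $O(n/\log m)$ taken holes. An argument with the advantages of both would settle the question.

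Two narrower problems concern variants of the formula. We have not treated the \emph{onto} clauses, which require every hole to be occupied and which the general bound of~\cite{razborov04} does allow. We have also not extended Theorem~\ref{rho-lb} to the functional clauses. There, a proof that may read a variable twice can locate a pigeon exactly and later forget its position, which removes the benefit of large pools.

Finally, our bounds determine the exponent only up to a large constant factor. It would be interesting to know whether the logarithm of the optimal regular size, with unlimited pigeons, is asymptotic to $c\sqrt n$ for some constant $c$.

\end{document}
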